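\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tw}{Tw}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fU}{\mathfrak U}
\newcommand{\bV}{\mathbf V}
\newcommand{\ho}{\mathbin{\widehat\otimes}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
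\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title[Maurer-Cartan moduli and representability]{Maurer-Cartan moduli and representability theorems in non-archimedean geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite-dimensional versal families for Maurer-Cartan elements of Banach dg algebras over a non-archimedean field, near every Berkovich point at which a Fredholm condition holds. We verify this condition for \v Cech algebras and deduce that perfect complexes on an arbitrary proper rigid analytic space form a locally geometric analytic stack. As an application, we prove that the Picard functor of a geometrically integral proper rigid space with a rational point is representable, in every characteristic and with no hypothesis on formal models. We also treat Quot functors, flat connections and Higgs bundles.
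\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A holomorphic structure on a vector bundle over a compact complex manifold is a Maurer-Cartan (MC) element of a Dolbeault algebra. This algebra is infinite-dimensional, but the method of Kuranishi \cite{Kur} cuts its MC moduli down to a finite-dimensional analytic space. The work of Toledo and Tong \cite{TT}, Block \cite{Block}, and Chuang, Holstein and Lazarev \cite{CHL} shows that MC elements describe much more than vector bundles: twisted modules over a suitable resolution of the structure sheaf model all perfect complexes. One would like to know that these larger MC moduli are still finite-dimensional geometric objects. For smooth proper schemes this is the theorem of To\"en and Vaqui\'e \cite{TV}. Its proof uses a compact generator, which an analytic space need not have.

In this paper we solve the problem over non-archimedean fields, where it is already difficult for line bundles. Let $K$ be any complete non-trivially valued non-archimedean field. Our main result, Theorem \ref{thm:main}, is that \emph{perfect complexes on any proper rigid analytic space $X$ over $K$ form a locally geometric analytic stack}. The space may be singular, non-reduced and non-algebraic. In particular, vector bundles on $X$ form an Artin stack. We deduce in Theorem \ref{thm:pic} that \emph{if $X$ is geometrically integral and has a rational point, then its Picard functor is represented by a separated $K$-analytic group without boundary}.

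For the analytification of a proper scheme, the moduli of perfect complexes were compared with their algebraic counterpart by Holstein and Porta \cite{HP}. Porta and Yu \cite{PY2} proved a representability criterion for derived analytic stacks, which takes geometricity of the underived stack as a hypothesis. The rigid Picard functor was shown to be representable by Hartl and L\"utkebohmert \cite{HL} for smooth $X$ with a strictly semistable formal model over a discrete valuation ring. The general problem is discussed by Heuer \cite{Heu}. Warner's thesis \cite{War} approaches it in characteristic zero through an analogue of Artin's criteria. We know of no earlier proof of our main result, or of the statement on the Picard functor in arbitrary characteristic.

The main difficulty is the presence of non-classical points. Kuranishi's argument is easily transposed to a vector bundle defined over $K$, but the small families obtained in this way do not cover the moduli stack. For example, the Jacobian of a curve with good reduction is not admissibly covered by its residue discs. We must therefore construct a family \emph{over $K$} through an object defined over a transcendental extension $L$. Kuranishi's construction over $L$ depends on a contracting homotopy, and a bounded $L$-linear operator on $V\ho L$ cannot in general be approximated by operators depending on finitely many parameters.

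We get around this by working only with \emph{tame} operators, the elements of $\End_K(V)\ho L$. These can be approximated. We prove that the twisted \v Cech complex of a proper rigid space is Fredholm within the tame operators, and that this suffices to carry out Kuranishi's construction over $K$. Since our dg algebras are associative, the gauge action involves no exponentials, and the characteristic plays no role.

Several ideas are taken from earlier work. The use of Banach spaces and nested covers in moduli problems goes back to Douady \cite{Dou} and to Forster and Knorr \cite{FK}, and the compactness of restriction maps is the basis of Kiehl's finiteness theorem \cite{Kie}. Behrend and Getzler \cite{BG} associate higher stacks of Banach analytic spaces to Banach dg algebras, and Wei \cite{Wei} studies deformations of cohesive modules on complex manifolds. Our treatment of the diagonal follows \cite{TV}.

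Section \ref{basic} introduces Fredholm MC elements, and Section \ref{versal} constructs versal families for them. In Section \ref{cech} we describe perfect complexes by twisted modules over \v Cech algebras and prove the Fredholm property. The main theorem is proved in Section \ref{moduli}. Section \ref{applications} contains a criterion for representability by an analytic space, and the applications. Facts on Banach spaces are gathered in an appendix. We work over a field and with underived test spaces; relative, derived and complex analytic versions are not treated.

\subsection{Notation and conventions}
Affinoid algebras and spaces are strictly $K$-affinoid. Points and neighbourhoods are understood in the sense of Berkovich \cite{Ber}, and $\cH(p)$ is the completed residue field of a point $p$. The values at $p$ of functions defined near $p$ are dense in $\cH(p)$. The \emph{interior} $\Int(S)$ of an affinoid $S$ consists of the points that some closed immersion of $S$ into a polydisc takes into the corresponding open polydisc. We use its standard properties \cite[\S2.5]{Ber}.

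A \emph{thickening} is a surjection $R\to\bar R$ of affinoid algebras with square-zero kernel. The words smooth and \'etale have their rigid analytic meaning, unless we say Berkovich \'etale. Thus a map of affinoids is smooth, respectively \'etale, if and only if it has the lifting property, respectively the unique lifting property, for thickenings \cite[\S2]{BLR}.

We write $U'\Subset U$ if a single closed immersion of $U$ into a polydisc takes $U'$ into the open polydisc. A rigid space is \emph{proper} if it is separated and has finite affinoid covers $(U_i')$ and $(U_i)$ with $U_i'\Subset U_i$. For such a space $X$ and an affinoid $S=\Sp R$ we put $X_R=X_S=X\times S$. Kiehl's theorem \cite{Kie}, \cite[9.6.3]{BGR} says that coherent sheaves on $X_R$ have finitely generated cohomology over $R$, and that Zariski closed subsets of $X_S$ have Zariski closed images in $S$.

For a Banach space $V$ and a commutative Banach $K$-algebra $R$ we write $V_R=V\ho_KR$, with the tensor norm, and $V_S=V_{\cO(S)}$. Differentials raise degree by one.

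The $\infty$-category $\Perf(\Sp R)$ consists of perfect complexes of $R$-modules. It satisfies flat descent on affinoids \cite{Mat}, and $\Perf(X)$ is defined for any rigid space by gluing. The \emph{amplitude} of a perfect complex is its Tor-amplitude.

\section{Maurer-Cartan elements for Banach algebras}\label{basic}
A \emph{Banach dg algebra} is a unital dg algebra $A$ over $K$, concentrated in finitely many degrees, whose components are Banach spaces of countable type and whose product and differential are bounded. Passing to an equivalent norm, we assume that the norm is submultiplicative and $\|1\|=1$.

For $x\in A_R^1$ put
\[
F(x)=dx+x^2,\qquad d_x=d+[x,-].
\]
The element $x$ is \emph{Maurer-Cartan} if $F(x)=0$. In that case $d_x^2=0$, and $(A_R,d_x)$ is the algebra twisting of \cite[\S2]{CHL}. An invertible $g\in A_R^0$ acts on the set $\MC(A_R)$ of MC elements by the gauge transformation
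\begin{equation}\label{eq:gauge}
g\cdot x=gxg^{-1}-(dg)g^{-1}=x-(d_xg)g^{-1}.
\end{equation}

\begin{defn}
Let $V,W$ be Banach spaces over $K$. An $R$-linear operator $V_R\to W_R$ is \emph{tame} if it lies in the subspace $\Hom_K(V,W)_R$, cf.\ Lemma \ref{lem:inject}. It is \emph{compact} if it has the form $\sum_n\lambda_n\otimes w_n$ with $\lambda_n\in V^*$, $w_n\in W_R$ and $\|\lambda_n\|\|w_n\|\to0$.
\end{defn}
Tame operators are closed under composition. We always measure them in the tensor norm, which bounds the operator norm. Multiplication by an element of $A_R$ is tame, and hence so is $d_x$. Compact operators are tame. Moreover, if $k$ is compact and $b$ is \emph{any} bounded $R$-linear operator, then $bk=\sum\lambda_n\otimes b(w_n)$ is compact.

\begin{defn}
An element $x\in\MC(A_R)$ is \emph{Fredholm} if there are a tame operator $h$ of degree $-1$ and a compact operator $k$ on $A_R$ with $d_xh+hd_x=1-k$.
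\end{defn}
This property is preserved by base change. Over a field it yields a Hodge decomposition by tame operators.

\begin{lemma}\label{lem:hodge}
Let $L$ be a complete extension of $K$ and let $x\in\MC(A_L)$ be Fredholm. There are a finite-dimensional graded $K$-vector space $H$ and tame operators $\iota:H_L\to A_L$, $\pi:A_L\to H_L$ and $s:A_L\to A_L[-1]$ such that
\[
1=\iota\pi+d_xs+sd_x,\qquad sd_xs=s.
\]
\end{lemma}
\begin{proof}
Let $h,k$ be as in the definition, and note that $k$ commutes with $d_x$. The space $Z$ of cocycles is complemented, so $k|_Z$ is the sum of an operator of finite rank and one of norm less than $1$. Hence $(1-k)Z$ has finite codimension in $Z$. It consists of coboundaries, so the cohomology is finite-dimensional and, by the open mapping theorem, the coboundaries form a closed subspace.

By Lemma \ref{lem:banach} there are bounded $L$-linear operators $\iota,\pi_0,s_0$ with
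\[
1=\iota\pi_0+[d_x,s_0],\qquad d_x\iota=0,\qquad\pi_0d_x=0,
\]
where $H_L$ is identified with the cohomology. The operator $\iota$ is tame since $H$ is finite-dimensional. Now
\[
1=k+[d_x,h]=\iota\pi_0k+[d_x,s_0k+h],
\]
and both $\pi=\pi_0k$ and $s_1=s_0k+h$ are tame. As $\pi d_x=0$, we have $d_xs_1d_x=d_x$. Then $s=s_1d_xs_1$ satisfies $d_xs=d_xs_1$, $sd_x=s_1d_x$ and $sd_xs=s$.
\end{proof}

\begin{defn}
Let $U$ be an affinoid. An element $z\in\MC(A_U)$ is \emph{versal} if the following holds for every thickening $R\to\bar R$. Given $\bar u\in U(\bar R)$ and $w\in\MC(A_R)$ lifting $\bar u^*z$, there are a lift $u\in U(R)$ of $\bar u$ and a lift $g\in A^0_R$ of $1$ with $g\cdot w=u^*z$.
\end{defn}
Versality is preserved by restriction to an affinoid domain of $U$.

\section{Versal families}\label{versal}
In this section we prove the following form of Kuranishi's theorem. The point $p$ is arbitrary, while the family $U$ is defined over $K$.

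\begin{thm}\label{thm:kuranishi}
Let $A$ be a Banach dg algebra, $S$ an affinoid and $y\in\MC(A_S)$. Let $p\in S$ be a point at which $y(p)$ is Fredholm. Then there are an affinoid $U$, a versal element $z\in\MC(A_U)$, an affinoid neighbourhood $S'$ of $p$ and a map $f:S'\to U$, such that $f(p)\in\Int(U)$ and $f^*z$ is gauge equivalent to $y|_{S'}$.
\end{thm}
\begin{proof}
\emph{Step 1: spreading out the Hodge decomposition.}
Apply Lemma \ref{lem:hodge} to $x_0=y(p)$ over $L=\cH(p)$. Let $P_0$ be the operator $sd_{x_0}$ on $A^0_L$. Let $\sigma_0$ and $\tau_0$ be the restrictions of $s$ to degrees $1$ and $2$, and let $\iota_0,\pi_0$ now denote the components of $\iota,\pi$ in degree $1$. Identify $H^1$ with $K^\ell$. Then
\[
P_0^2=P_0,\qquad P_0\sigma_0=\sigma_0,\qquad \sigma_0d_{x_0}P_0=P_0,\qquad
1=\iota_0\pi_0+\tau_0d_{x_0}+d_{x_0}\sigma_0,
\]
the last identity holding on $A^1_L$. Choose $C>1$ larger than the norms of $d$, $x_0$ and these five operators. Then choose $\epsilon\in|K^\times|$ and $\delta>0$ with
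\[
C^3\epsilon<1,\qquad C^3\delta<\epsilon.
\]

Each of $x_0,P_0,\sigma_0,\tau_0,\iota_0,\pi_0$ lies in a space of the form $W\ho L$ with $W$ a Banach space over $K$. This is where tameness is used. We may therefore approximate them arbitrarily well by finite sums of tensors whose coefficients are the values at $p$ of functions $r_1,\dots,r_N$ defined near $p$. These functions define a map $r$ from a neighbourhood of $p$ to affine space $\mathbb A^N$. Put $b=r(p)$.

Replacing $r_j$ by the $j$th coordinate, we get tensors with polynomial coefficients. At $b$ they satisfy the above identities, and the MC equation, up to an error that we can make as small as we like. By Lemma \ref{lem:spread} the same estimates hold on a Weierstrass domain $B$ in a polydisc, which is a neighbourhood of $b$ in $\mathbb A^N$, for a suitable norm on $\cO(B)$. By Lemma \ref{lem:idempotent} we can correct the approximation of $P_0$ to an exact idempotent $P$. We then multiply the approximation of $\sigma_0$ by $P$ on the left.

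The result is an element $x\in A^1_B$ and tame operators $P,\sigma,\tau,\iota,\pi$ over $B$, all of norm less than $C$, such that $P^2=P$, $P\sigma=\sigma$ and
\begin{equation}\label{eq:estimates}
\|F(x)\|<\delta,\qquad\|\sigma d_xP-P\|<\delta,\qquad\|e\|<\delta,\qquad\|y(p)-x(b)\|<\delta.
\end{equation}
Here $e=1-\iota\pi-\tau d_x-d_x\sigma$, acting on $A^1_B$. We use the same letters for the pullbacks of these data along any map to $B$.

\emph{Step 2: the family.}
Let $D$ be the closed polydisc of radius $\epsilon$ with coordinates $\xi=(\xi_1,\dots,\xi_\ell)$. Over $B\times D$ consider the equation
\begin{equation}\label{eq:fixed}
\eta=\iota\xi-\tau\big(F(x)+\eta^2\big)+e\eta.
\end{equation}
The right hand side preserves the ball $\|\eta\|\le C\epsilon$ in $A^1_{B\times D}$, and has Lipschitz constant at most $\max(C^2\epsilon,\delta)<1$ there. Let $\eta$ be the unique solution in this ball. Define $U\subset B\times D$ by the equations
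\begin{equation}\label{eq:slice}
F(x+\eta)=0,\qquad\sigma\eta=0,\qquad\pi\eta=\xi.
\end{equation}
Precisely, $U$ is cut out by the ideal generated by their coordinates in Schauder bases of $A^2$, $A^0$ and $K^\ell$. Ideals of affinoid algebras are closed, so $U$ is an affinoid. It carries the MC element $z=x+\eta$.

We will twice use the following observation. Suppose that, over some affinoid mapping to $B$, an element $\eta'$ satisfies $F(x+\eta')=0$ and $\sigma\eta'=0$. Then $d_x\eta'=-F(x)-\eta'^2$. By the definition of $e$, it follows that $\eta'$ solves \eqref{eq:fixed} with $\xi=\pi\eta'$. If $\eta''$ is another solution of \eqref{eq:fixed} with the same $\xi$, then $\Delta=\eta'-\eta''$ satisfies
\begin{equation}\label{eq:difference}
\Delta=-\tau(\eta'\Delta+\Delta\eta'')+e\Delta.
\end{equation}

\emph{Step 3: versality.}
Let $R\to\bar R$ be a thickening with kernel $I$, let $\bar u\in U(\bar R)$, and let $w\in\MC(A_R)$ lift $\bar u^*z$. Since $B$ is smooth, we can lift the image of $\bar u$ in $B(\bar R)$ to $B(R)$. Then $\sigma(w-x)$ lies in $P(A^0\ho I)$.

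The tame operator $T=\sigma d_zP+1-P$ over $U$ commutes with $P$. It is invertible, since $\|T-1\|\le\max(\delta,C^3\epsilon)<1$. It acts on $A^0\ho I$ through $\bar u$. Put $\gamma=T^{-1}\sigma(w-x)$ and $g=1+\gamma$. Then $g\cdot w=w-d_w\gamma$ by \eqref{eq:gauge}, so $\eta'=g\cdot w-x$ satisfies $\sigma\eta'=0$.

The element $\xi=\pi\eta'$ lifts the $D$-coordinate of $\bar u$. We thus obtain a lift $u\in(B\times D)(R)$ of $\bar u$. Both $\eta'$ and $\eta''=u^*\eta$ solve \eqref{eq:fixed}, and their difference $\Delta$ lies in $A^1\ho I$. On this module the right hand side of \eqref{eq:difference} is induced by a tame operator over $U$ of norm less than $1$. Hence $\Delta=0$. So $u^*\eta=\eta'$ satisfies \eqref{eq:slice}, which means that $u\in U(R)$. Finally $u^*z=g\cdot w$.

\emph{Step 4: the map $f$.}
By Lemma \ref{lem:spread} there is a neighbourhood $S'\subset r^{-1}(B)$ of $p$, with a norm on $\cO(S')$, for which the bounds of Step 1 hold and $\|y-x\|<\delta$. In particular $\|\sigma d_yP-P\|\le C^2\delta$. For $\gamma\in PA^0_{S'}$ of norm less than $1$, formula \eqref{eq:gauge} shows that the condition $\sigma((1+\gamma)\cdot y-x)=0$ is equivalent to
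\[
\gamma=\sigma(y-x)-(\sigma d_yP-P)\gamma+\sigma\big((d_y\gamma)\,\gamma(1+\gamma)^{-1}\big).
\]
The right hand side preserves the ball $\|\gamma\|\le C\delta$ in $PA^0_{S'}$, with Lipschitz constant at most $C^3\delta<1$. Let $\gamma$ be its fixed point, and put $\eta'=(1+\gamma)\cdot y-x$ and $\xi=\pi\eta'$.

We have $\|\eta'\|\le C^2\delta$ and $\|\xi\|\le C^3\delta<\epsilon$. So $f=(r,\xi)$ maps $S'$ to $B\times D$ and takes $p$ to an interior point. Both $\eta'$ and $\eta''=f^*\eta$ solve \eqref{eq:fixed}. The right hand side of \eqref{eq:difference} is a tame operator whose norm at $p$ is less than $1$. After shrinking $S'$ by Lemma \ref{lem:spread}, it has norm less than $1$ over $S'$, and so $\eta'=\eta''$. Thus $f$ factors through $U$, and $f^*z=(1+\gamma)\cdot y$.
\end{proof}

\section{Twisted modules over \v Cech algebras}\label{cech}
In this section we express perfect complexes as MC elements and show that these elements are Fredholm when the space is proper. Let $X$ be a separated rigid space with a finite affinoid cover $\fU=(U_1,\dots,U_m)$. For $\alpha=(i_0<\dots<i_q)$ let $U_\alpha$ be the corresponding intersection, which is affinoid.

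\subsection{Twisted complexes and perfect complexes}
Let $R$ be an affinoid algebra. Consider families $M=(M_i)$, where $M_i$ is a bounded graded module over $\cO(U_i)_R$, finitely generated and projective in each degree. For two such families put
\[
C(M,N)=\bigoplus_{\alpha=(i_0<\dots<i_q)}\Hom_{\cO(U_\alpha)_R}\big(M_{i_q}|_{U_\alpha},N_{i_0}|_{U_\alpha}\big)[-q].
\]
Composition is the cup product. The differential $d$ is the alternating sum of the inner faces, those omitting an index other than $i_0$ and $i_q$.

An MC element $a$ of $C(M,M)$ consists of differentials $a_i$ on the $M_i$, chain maps $a_{ij}:M_j\to M_i$ on $U_{ij}$, and higher homotopies. We call $a$ \emph{cartesian} if all $a_{ij}$ are quasi-isomorphisms. The pairs $(M,a)$ with $a$ cartesian form a dg category $\Tw(\fU,R)$. The morphisms from $(M,a)$ to $(N,b)$ are $C(M,N)$ with the differential $\phi\mapsto d\phi+b\phi-(-1)^{|\phi|}\phi a$. If $X$ is affinoid, a bounded complex $Q$ of finitely generated projective modules on $X_R$ has an associated \emph{constant} object $c(Q)$, with $a_{ij}=1$ and no higher homotopies.

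These are the twisted complexes of \cite{TT}. The next result is the version for ordered cochains of a well-known statement, cf.\ \cite{BHW}.

\begin{prop}\label{prop:model}
The dg category $\Tw(\fU,R)$ models $\Perf(X_R)$, compatibly with base change and restriction. The object $(M,a)$ restricts to $(M_i,a_i)$ on $U_i$. For a given perfect complex, the local models $(M_i,a_i)$ may be prescribed arbitrarily.
\end{prop}
\begin{proof}
We use induction on $m$, the case $m=1$ being the definition. Let $X'=U_2\cup\dots\cup U_m$ with its cover $\fU'$, and let $X''=U_1\cap X'$ with the induced cover $\fU''$.

An object of $\Tw(\fU,R)$ consists of a complex $M_1$ on $U_1$, an object $M'$ of $\Tw(\fU',R)$, and the components $a_{1i_1\dots i_q}$. The MC equation says that these components form a closed morphism $M'|_{X''}\to c(M_1)$ of degree zero in $\Tw(\fU'',R)$. The $a_{1j}$ are quasi-isomorphisms exactly when this morphism is an equivalence. Likewise $C(M,N)$ is the sum of $\Hom(M_1,N_1)$, $C(M',N')$ and $C(M'|_{X''},c(N_1))[-1]$.

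This is the standard model of a homotopy fibre product of dg categories \cite{BB}. By induction and descent it models
\[
\Perf(U_{1,R})\times_{\Perf(X''_R)}\Perf(X'_R)=\Perf(X_R).
\]
The last assertion follows by the same induction.
\end{proof}

Given finite-dimensional graded vector spaces $V=(V_i)$, let $A(\fU,V)$ be the Banach dg algebra $C(M,M)$ for $M_i=V_i\otimes\cO(U_i)$ and $R=K$. The cartesian MC elements of $A(\fU,V)_R$ are the objects of $\Tw(\fU,R)$ whose local models are free on the $V_i$. Gauge transformations are isomorphisms between such objects.

\begin{rk}
If all $V_i$ are equal to one space $V_0$, then $A(\fU,V)$ is an algebra twisting of $\check C(\fU,\cO)\otimes\End V_0$. Its MC elements are then finitely generated twisted modules over the \v Cech algebra, in the sense of \cite[\S3]{CHL}.
\end{rk}

\begin{lemma}\label{lem:open}
If $z\in\MC(A(\fU,V)_S)$ is cartesian at a point $p$ of $S$, then it is cartesian on a neighbourhood of $p$.
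\end{lemma}
\begin{proof}
The cone of $z_{ij}$ is a bounded complex of free modules which is contractible at $p$. Approximate a contraction by a matrix $h$ defined near $p$. By Lemma \ref{lem:spread}, on a smaller neighbourhood the commutator of $h$ with the differential is at distance less than $1$ from the identity. It is then both invertible and null-homotopic.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $R\to\bar R$ be a thickening, let $(N,b)\in\Tw(\fU,R)$, and let $\bar w\in\MC(A(\fU,V)_{\bar R})$ be cartesian. Any equivalence $\bar\phi:(\bar N,\bar b)\to\bar w$ lifts to an equivalence $\phi:(N,b)\to w$, where $w\in\MC(A(\fU,V)_R)$ is a cartesian lift of $\bar w$.
\end{lemma}
\begin{proof}
Let $I$ be the kernel. Choose arbitrary lifts $w$ and $\phi$, and put $G=d\phi+w\phi-\phi b$. Both $F(w)$ and $G$ have coefficients in $I$. For the twisted differentials, denoted $\partial$, we have $\partial F(w)=0$ and $\partial G=F(w)\bar\phi$.

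Since $\bar\phi$ is a homotopy equivalence, composition with it is a quasi-isomorphism on the Hom complexes with coefficients in $I$. Hence $F(w)=\partial\mu$ and $G=\mu\bar\phi+\partial\nu$ for some $\mu,\nu$ with coefficients in $I$. Replacing $w$ by $w-\mu$ and $\phi$ by $\phi-\nu$ makes $F(w)$ and $G$ vanish. A map of perfect complexes which is a quasi-isomorphism modulo $I$ is a quasi-isomorphism. So $w$ is cartesian and $\phi$ is an equivalence.
\end{proof}

\subsection{The Fredholm property}
Assume now that $X$ is proper, and that there is a second cover $\fU'$ with $U_i'\Subset U_i$.

\begin{thm}\label{thm:fredholm}
Every cartesian element $x\in\MC(A(\fU,V)_R)$ is Fredholm.
\end{thm}
\begin{proof}
Let $\rho:A(\fU,V)_R\to A(\fU',V)_R$ be the restriction map, both sides carrying the differential twisted by $x$.

We first note that $\rho$ is compact. As $X$ is separated, $U'_\alpha\Subset U_\alpha$ for each $\alpha$. So $\cO(U_\alpha)$ is a quotient of the algebra of a polydisc whose normalized monomials tend to zero in $\cO(U'_\alpha)$. The quotient map has a bounded $K$-linear section by Lemma \ref{lem:banach}, and compactness follows.

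It now suffices to show that $\rho$ is a homotopy equivalence in the additive category of tame operators. Indeed, a tame homotopy inverse $j$ gives a tame homotopy between $1$ and the compact operator $j\rho$.

Shrinking one member of the cover at a time, we may assume for this purpose that $\fU$ and $\fU'$ differ only in the index $i$. Let $J$ and $J'$ be the subcomplexes of cochains supported on those $\alpha$ that contain $i$. They are degreewise direct summands, and $\rho$ is the identity on the quotients. So it is enough to contract the cone of $J\to J'$.

If $i\in\alpha$ then $U_\alpha\subset U_i$. Thus this cone depends only on the restriction of $x$ to the cover $(U_j\cap U_i)_j$ of $U_i$. The same construction makes sense for any pair of twisted complexes on that cover with free local models. It is a dg bifunctor of the pair, and morphisms act on it by multiplication, hence by tame operators. By Proposition \ref{prop:model}, the restriction of $x$ is homotopy equivalent to the constant object $c(V_i\otimes\cO(U_i)_R,x_i)$. We may therefore replace it by this constant object.

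The cone now has a finite, degreewise split filtration by the degree in $\End V_i$. Each graded piece is a finite sum of shifts of $Q_R$, where $Q$ is the corresponding cone for the sheaf $\cO_X$ with its ordinary \v Cech differential. The complex $Q$ is defined over $K$ and is quasi-isomorphic to the cone of $\check C(\fU,\cO)\to\check C(\fU',\cO)$. It is acyclic by Tate's theorem, and so has a bounded $K$-linear contraction by Lemma \ref{lem:banach}. A finite, degreewise split extension of contractible complexes in an additive category is contractible.
\end{proof}

\section{Moduli of perfect complexes}\label{moduli}
\subsection{Generalities on analytic stacks}
A \emph{stack} is a sheaf of spaces on affinoids, for the topology of finite, jointly surjective families of \'etale maps. We use the usual inductive definition of geometric stacks \cite{PY1}. A stack is $n$-geometric if its diagonal is representable by $(n-1)$-geometric stacks and it admits a jointly epimorphic family of smooth maps from affinoids. It is \emph{geometric} if it is $n$-geometric for some $n$, and \emph{locally geometric} if it is a filtered union of open geometric substacks. An \emph{Artin stack} is a geometric stack with values in groupoids.

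\begin{defn}
A map of stacks $Y\to Y'$ is \emph{formally smooth} if
\[
Y(R)\to Y(\bar R)\times_{Y'(\bar R)}Y'(R)
\]
is surjective on $\pi_0$ for every thickening. A \emph{chart} of $Y$ is a formally smooth map $W\to Y$ from an affinoid. We say that $Y$ has \emph{enough charts} if, for each map $S\to Y$ from an affinoid and each $p\in S$, the map lifts on a neighbourhood of $p$ to some chart $W$, with $p$ going to $\Int(W)$.
\end{defn}

Let $N$ be a bounded complex of finitely generated projective $\cO(U)$-modules, where $U$ is affinoid. The \emph{linear stack} $\bV(N)$ sends an affinoid $T\to U$ to the space associated with $\tau_{\le0}(N\otimes\cO(T))$. The cocycles of degree zero form a closed subspace $Z(N)$ of the total space of $N^0$. The map $Z(N)\to\bV(N)$ is surjective on affinoid points. It is formally smooth because elements of $N^{-1}\otimes\bar R$ can be lifted.

The fibre product of this map with itself is $Z(N)\times_U\bV(N^{<0}[-1])$. By induction on the lowest degree of $N$, the map is smooth and $\bV(N)$ is $n$-geometric, with $n$ depending only on that degree.

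We call a map of stacks \emph{quasi-linear} if each of its base changes to an affinoid is a Zariski locally closed substack of a linear stack.

\begin{lemma}\label{lem:charts}
Let $Y\to U$ be quasi-linear, with $U$ affinoid. Let $S\to Y$ be a map from an affinoid, and let $p\in S$ map to $\Int(U)$. Then this map lifts near $p$ to a chart $W$ of $Y$, with $p$ going to $\Int(W)$. Consequently, a stack which is quasi-linear over a stack with enough charts has enough charts.
\end{lemma}
\begin{proof}
Write $Y\subset\bV(N)$. The map from $S$ lifts to the preimage $Z$ of $Y$ in $Z(N)$. The space $Z$ is formally smooth over $Y$. It is Zariski locally closed in a vector bundle, so it has no boundary over $U$. Take for $W$ an affinoid neighbourhood in $Z$ of the image of $p$. The last assertion follows since formally smooth maps are stable under base change and composition.
\end{proof}

\begin{lemma}\label{lem:geometric}
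Let $Y$ have enough charts and a quasi-linear diagonal, for which the complexes $N$ can be chosen with a common lower bound. Then $Y$ is geometric.
\end{lemma}
\begin{proof}
The diagonal is representable by $n$-geometric stacks for a fixed $n$. Let $W\to Y$ be a chart and $S\to Y$ a map from an affinoid. The stack $W\times_YS$ is quasi-linear over $W\times S$, so it has an atlas of affinoids that are formally smooth over it. These are formally smooth over $S$, hence smooth. Thus charts are smooth. They are jointly epimorphic because affinoids are compact.
\end{proof}

\subsection{The stack of perfect complexes}
Let $X$ be proper, and fix covers $\fU',\fU$ with $m$ members as in Theorem \ref{thm:fredholm}. Let $\Perf_X$ be the stack sending $S$ to the space of objects of $\Perf(X_S)$. Let $\Perf_X^{[a,b]}$ be the substack of complexes with amplitude in $[a,b]$.

For $E\in\Perf(X_S)$ and an integer $j$, the set of points of $X_S$ at which the derived fibre of $E$ has non-zero $j$th cohomology is Zariski closed. So is its image in $S$. Hence $\Perf_X^{[a,b]}$ is open in $\Perf_X$. Applying the same remark to a cone, we see that being an equivalence is a Zariski open condition on a morphism.

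\begin{lemma}\label{lem:hom}
Let $E,E'\in\Perf(X_R)$ have amplitude in $[a,b]$. Then $\RHom(E,E')$ is a perfect $R$-complex of amplitude in $[a-b,\,b-a+m-1]$, and it commutes with affinoid base change. In particular, the stack $\Isom(E,E')$ is open in a linear stack over $\Sp R$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:model}, $\RHom(E,E')$ is computed by a complex $C(M,M')$ lying in the stated degrees. Its terms are direct summands of Banach modules $c_0\ho R\cong R\langle T\rangle$. They are therefore flat, and projective as Banach modules.

The cohomology is finitely generated by Kiehl's theorem. So there is a quasi-isomorphism $N\to C(M,M')$ from a bounded complex of finitely generated projective modules. Its cone is a bounded acyclic complex of projective Banach modules, hence has a bounded contraction. The quasi-isomorphism therefore survives completed base change. It follows that the stack of maps from $E$ to $E'$ is $\bV(N)$.
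\end{proof}

\begin{lemma}\label{lem:free}
Suppose that $E\in\Perf(X_S)$ is represented on each $U_i\times S$ by a bounded complex of finitely generated free modules. Then, near any $p\in S$, the corresponding map $S\to\Perf_X$ lifts to a chart $U$, with $p$ going to $\Int(U)$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:model}, $E$ is given by a cartesian MC element $y$ of some $A(\fU,V)_S$. It is Fredholm by Theorem \ref{thm:fredholm}. Let $U,z,f$ be provided by Theorem \ref{thm:kuranishi}.

Being cartesian is gauge invariant and can be tested after a field extension, so $z$ is cartesian at $f(p)$. By Lemma \ref{lem:open} we may shrink $U$ around $f(p)$, and the domain of $f$ accordingly, so that $z$ is cartesian. It then defines a map $U\to\Perf_X$, through which $f$ lifts $E$. Lemma \ref{lem:lift} and the versality of $z$ together say that this map is formally smooth.
\end{proof}

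\begin{thm}\label{thm:main}
Let $X$ be a proper rigid analytic space over $K$. For all $a\le b$, the stack $\Perf_X^{[a,b]}$ is geometric and has enough charts. In particular, $\Perf_X$ is locally geometric.
\end{thm}
\begin{proof}
By Lemmas \ref{lem:geometric} and \ref{lem:hom}, it suffices to find enough charts. Let $E\in\Perf(X_S)$ have amplitude in $[a,b]$, and let $p\in S$. Its local models need not be free, and we reduce to that case by adding an odd shift, as in \cite{Tho}.

Choose an odd integer $n>b-a+m$. The class of $E\oplus E[n]$ in $K_0(\cO(U_i)_S)$ is zero, so this complex has free local models. By Lemma \ref{lem:free}, after shrinking $S$ there are a chart $U\to\Perf_X$, given by a complex $\cG$ on $X_U$, and a map $f:S\to U$ with $f^*\cG\simeq E\oplus E[n]$ and $f(p)\in\Int(U)$.

Shrinking $U$ and $S$, we may assume that all derived fibres of $\cG$ have cohomology only in degrees $[a-n,b-n]\cup[a,b]$. There is a gap between these intervals, so local minimal models of $\cG$ split into two summands. Hence
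\[
\cG'=\tau_{\le b-n}\cG,\qquad\cG''=\tau_{>b-n}\cG
\]
are perfect, with amplitudes in the two intervals, and commute with base change.

Let $Y=\Isom(\cG''[n],\cG')$. This stack is quasi-linear over $U$, and $f$ lifts to it. The complex $\cG''$ defines a map $Y\to\Perf_X^{[a,b]}$, whose composite with $S\to Y$ classifies $E$. By Lemma \ref{lem:charts}, it remains to show that $Y\to\Perf_X^{[a,b]}$ is formally smooth.

Let $R\to\bar R$ be a thickening and $(\bar u,\bar\phi)\in Y(\bar R)$. Let $M\in\Perf(X_R)$ be given together with an equivalence $\bar\psi:\bar M\to\bar u^*\cG''$. The triangle $\bar u^*\cG'\to\bar u^*\cG\to\bar u^*\cG''$ splits, because its class lies in $\Ext^{n+1}(\bar M,\bar M)$, which is zero by Lemma \ref{lem:hom}. So there is an equivalence
\[
\bar M\oplus\bar M[n]\to\bar u^*\cG
\]
whose two truncations are $\bar\psi$ and $\bar\phi\circ\bar\psi[n]$. Since $U$ is a chart, it lifts to an equivalence $M\oplus M[n]\to u^*\cG$ for some lift $u\in U(R)$ of $\bar u$. The truncations of this equivalence give the required lifts of $\bar\psi$ and $\bar\phi$.
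\end{proof}

Taking $a=b=0$, we obtain the following.
\begin{cor}\label{cor:bun}
The stack $\Bun_X$ of vector bundles on a proper rigid analytic space is an Artin stack with enough charts.\qed
\end{cor}

\section{Applications}\label{applications}
\subsection{Representability by analytic spaces}
We will use the following theorem of Conrad and Temkin \cite[Theorem 1.2.2]{CT}. If $\cR\rightrightarrows U$ is a Berkovich \'etale equivalence relation of $K$-analytic spaces and $\cR\to U\times U$ is a closed immersion, then the quotient exists and is separated. It is good and strictly analytic if $U$ is.

To apply it, we have to cut smooth charts down to \'etale ones. The fibre through a non-classical point is defined only over a larger field, while the slice has to be defined over $K$. Noether normalization provides such a slice.

\begin{prop}\label{prop:space}
Let $Y$ be a sheaf of sets with enough charts, whose diagonal is representable by closed immersions. Then $Y$ is represented by a separated, good, strictly $K$-analytic space without boundary.
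\end{prop}
\begin{proof}
Let $W\to Y$ be a chart and $t\in\Int(W)$. The relation $\cR=W\times_YW$ is closed in $W\times W$, and its first projection is smooth. Let $\Phi\subset W_L$ be the fibre of this projection over $t$, where $L=\cH(t)$.

Choose a Weierstrass domain $W_0\subset\Int(W)$ containing $t$. As $\cO(W)$ is dense in $\cO(W_0)$, there are $z_1,\dots,z_N\in\cO(W)$ embedding $W_0$ as a closed subspace of the unit polydisc. The space $\Phi_0=\Phi\cap W_{0,L}$ is a non-empty smooth $L$-affinoid. Let $e$ be its dimension, and let $\Phi_1$ be a connected component of dimension $e$.

The proof of Noether normalization \cite[5.2.4, 6.1.2]{BGR} uses only substitutions of the form $z_i\mapsto z_i+z_j^c$. It therefore gives polynomials $g_1,\dots,g_e$ in the $z_i$ with integer coefficients that define a finite map $g$ from $\Phi_0$ to the unit $e$-polydisc over $L$.

Add to the $g_i$ linear forms in the $z_j$ with small coefficients in $K$. This does not change the reduction of $g$, so $g$ stays finite \cite[6.3.5]{BGR}. The $dz_j$ span the cotangent spaces of $\Phi_1$. So the Jacobian determinant at a fixed classical point of $\Phi_1$ is a non-zero polynomial in the added coefficients, and we may choose them so that it does not vanish. Then $g|_{\Phi_1}$ is finite, surjective, and \'etale over the complement of a proper Zariski closed subset. The $K$-points of the polydisc are Zariski dense over $L$. Hence there are $c\in K^e$ and $v\in\Phi_1$ such that $g(v)=c$ and $g|_\Phi$ is \'etale at $v$.

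Let $W'$ be the open subspace of $\{g=c\}\cap\Int(W)$ consisting of those $w$ for which the $dg_i$, pulled back by the second projection, form a basis of $\Omega_{\cR/W}$ at $(w,w)$. Equivalent points have the same fibre in $\cR$, so the condition at $(w,w)$ is equivalent to the same condition at any point $(w_1,w)$ of $\cR$. The Jacobian criterion shows that $W\times_YW'\to W$ is \'etale. The point $v$ shows that its image contains $t$.

It follows that $W'\to Y$ has the unique lifting property for thickenings. Indeed, given $\bar w\in W'(\bar R)$ and a lift $y\in Y(R)$ of its image, first lift $\bar w$ to $w_1\in W(R)$ over $y$. The lifts of $\bar w$ in $W'(R)$ over $y$ are then the lifts of $(\bar w,\bar w)$ in $(W\times_YW')(R)$ over $w_1$, and there is exactly one.

Let $U$ be the disjoint union of the spaces $W'$, over a set of representatives of the pairs $(W,t)$. It has no boundary. For an affinoid $S\to Y$, the space $S\times_YU$ is closed in $S\times U$. It is \'etale and without boundary over $S$, hence Berkovich \'etale \cite[Corollary 5.4.8]{Duc}. It surjects onto $S$ because $Y$ has enough charts. Thus $Y$ is the sheaf quotient of $U$ by the closed Berkovich \'etale relation $U\times_YU$, and the theorem of Conrad and Temkin applies. The quotient has no boundary since $U$ has none.
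\end{proof}

\subsection{The Picard functor}
\begin{thm}\label{thm:pic}
Let $X$ be a proper, geometrically reduced and geometrically irreducible rigid analytic space over $K$, with $X(K)\neq\emptyset$. Then the functor
\[
\Pic_X:S\mapsto\Pic(X_S)/\Pic(S)
\]
is represented by a separated, good, strictly $K$-analytic group without boundary.
\end{thm}
\begin{proof}
We have $H^0(X,\cO)=K$, and hence $H^0(X_R,\cO)=R$ for every $R$. So $\Pic_X$ is the sheaf of line bundles trivialized along a fixed rational point. Over the stack of line bundles it is the complement of the zero section in a line bundle. By Corollary \ref{cor:bun} and Lemma \ref{lem:charts} it has enough charts.

It remains to check that, for a line bundle $\cL$ on $X_R$, the subfunctor of $\Sp R$ on which $\cL$ comes from the base is a closed subspace. This is the seesaw argument \cite[\S10]{Mum}. By Lemma \ref{lem:hom} there is a finitely generated $R$-module $Q$ with $H^0(X_{R'},\cL)=\Hom_R(Q,R')$ for all affinoid $R$-algebras $R'$. Define $Q^-$ in the same way from $\cL^{-1}$.

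Since $X$ is geometrically integral, the fibre of $\cL$ at a classical point is trivial exactly when the point lies in the supports of both $Q$ and $Q^-$. This is a Zariski closed condition. Near such a point $Q$ is cyclic, say $Q=R/J$. If $\cL$ comes from the base over $R'$, then $Q\otimes R'$ is invertible and so $JR'=0$. Conversely, the universal section over $R/J$ trivializes $\cL$ on the given fibre, and by properness over a Zariski neighbourhood of the point. So the subfunctor is an immersion with closed image. Proposition \ref{prop:space} now applies, and the group structure comes from the Yoneda lemma.
\end{proof}

\begin{rk}
Under their semistability hypothesis, Hartl and L\"utkebohmert \cite{HL} also determine the structure of the identity component of $\Pic_X$. Our argument does not address that question.
\end{rk}

\subsection{Quot functors}
For projective $X$ the following result is contained in \cite{Con}. We understand that the Hilbert functor has also been treated by means of formal models in unpublished work of Conrad and Gabber.

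\begin{thm}
Let $X$ be smooth and proper, and let $G$ be a coherent sheaf on $X$. The functor $\Quot_G$ of $S$-flat coherent quotients of $G_S$ is represented by a separated, good, strictly $K$-analytic space without boundary.
\end{thm}
\begin{proof}
Since $X$ is smooth, $S$-flat coherent sheaves on $X_S$ are perfect, with amplitude in $[-\dim X,0]$. They form an open substack $\mathrm{Coh}_X$ of $\Perf_X$, because the flat locus of a coherent sheaf is Zariski open \cite[Theorem 10.3.2]{Duc} and $X$ is proper.

The fibre of $\Quot_G\to\mathrm{Coh}_X$ over a sheaf $E$ is the open locus of surjections in $\bV(\RHom(G_S,E))$. So $\Quot_G$ has enough charts.

Two quotients agree exactly when the kernel of each maps to zero in the other. The kernels are flat. The relevant complexes $\RHom$ therefore have amplitude in non-negative degrees, and their linear stacks are closed subspaces of vector bundles. The vanishing of a section is a closed condition, so Proposition \ref{prop:space} applies.
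\end{proof}

\subsection{Flat connections and Higgs bundles}
We end with the de Rham and Dolbeault moduli stacks.

\begin{thm}
Let $X$ be smooth and proper. The stacks of vector bundles with a flat connection and of Higgs bundles on $X$ are Artin stacks.
\end{thm}
\begin{proof}
Let $E$ be a vector bundle on $X_S$, and let $J^1E$ be its bundle of $1$-jets relative to $S$. A connection on $E$ is a map $E\to J^1E$ splitting the projection, and a Higgs field is a map $E\to E\otimes\Omega^1_X$. By Lemma \ref{lem:hom}, maps between two vector bundles form a closed subspace of a vector bundle over $S$. The splitting and integrability conditions are equalities of such maps, so they are closed. Thus both stacks are representable over $\Bun_X$, and we conclude by Corollary \ref{cor:bun}.
\end{proof}

\appendix
\section{Banach spaces}
The first lemma collects standard facts, see \cite[Theorem 3.16]{vR} and \cite{Gru}. It holds over any complete non-trivially valued non-archimedean field.

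\begin{lemma}\label{lem:banach}
A Banach space of countable type is finite-dimensional or isomorphic to $c_0$, and each of its closed subspaces is complemented. Consequently, a bounded acyclic complex of such spaces has a bounded contraction. A finite-dimensional normed space has a $\theta$-orthogonal basis for every $\theta<1$. Completed tensor products preserve isometric embeddings and short exact sequences of Banach spaces.\qed
\end{lemma}

\begin{lemma}\label{lem:inject}
The natural map $\Hom_K(V,W)\ho R\to\Hom_R(V_R,W_R)$ is injective.
\end{lemma}
\begin{proof}
An element of the source lies in $\Hom_K(V,W)\ho R_0$ for a closed subspace $R_0\subset R$ of countable type. Write it as $\sum\phi_n\otimes r_n$, where $(r_n)$ is a Schauder basis of $R_0$. If it acts by zero, then $\sum\phi_n(v)\otimes r_n=0$ in $W\ho R_0$ for every $v\in V$. So all $\phi_n$ vanish.
\end{proof}

\begin{lemma}\label{lem:spread}
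Let $p$ be a point of an affinoid $S$. Suppose given finitely many Banach spaces $W_j$ and elements $w_j\in(W_j)_S$ with $\|w_j(p)\|<c_j$. There are a Weierstrass neighbourhood $S'$ of $p$ and a Banach algebra norm on $\cO(S')$ for which $\|w_j\|<c_j$ for all $j$.
\end{lemma}
\begin{proof}
We treat one element $w$. The restriction map constructed below does not increase norms, so the general case follows by repetition.

Write $w=w'+\sum v_i\otimes g_i$, where the sum is finite, $\|w'\|<c$, and the $v_i$ are $\theta$-orthogonal. They remain $\theta$-orthogonal over $\cH(p)$. For $\theta$ close enough to $1$ we therefore have $\|v_i\|\,|g_i(p)|<c$ for all $i$. Choose $\rho_i$ in the divisible closure of $|K^\times|$ with $|g_i(p)|<\rho_i<c/\|v_i\|$. Let $S'=\{|g_i|\le\rho_i\}$, with the quotient norm from $\cO(S)\langle\rho^{-1}T\rangle$. Then $\|g_i\|\le\rho_i$ and $\|w\|<c$.
\end{proof}

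\begin{lemma}\label{lem:idempotent}
Let $P'$ be an element of a non-archimedean Banach algebra with $\|P'\|\le C$ and $\|P'^2-P'\|\le\delta<1$, where $C\ge1$. There is an idempotent $P$ with $\|P-P'\|\le C\delta$.
\end{lemma}
\begin{proof}
Put $q=P'^2-P'$ and $P''=P'-(2P'-1)q$. Then $\|P''-P'\|\le C\|q\|$ and $P''^2-P''=q^2(4q-3)$. Iteration of this step converges to the required idempotent.
\end{proof}

\end{document}
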